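# Characterizing finitely generated differential and difference fields by a single axiom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely generated differential field and every finitely generated difference field of characteristic zero is bi-interpretable with the ring of integers. Hence one first-order sentence determines it up to isomorphism among all finitely generated structures of its kind. The underlying field may have infinite transcendence degree, or be an infinite algebraic extension of a function field. For fields without operators this is the characteristic zero case of a theorem of Dittmann and Pop.

## 1. Introduction

By an *operator field* we mean a field with one of the following three kinds of structure:

- finitely many commuting derivations;
- an endomorphism $\sigma$;
- an automorphism $\sigma$ together with its inverse.

The first kind are the *differential fields*, and the other two are the *difference fields*. The operators are part of the language, and "definable" always allows parameters. An operator field is *finitely generated* if some finite tuple lies in no proper subfield stable under the operators.

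The underlying field is then usually not finitely generated. Examples are the differential field $\mathbb Q(y,y',y'',\dots)$, the field $\mathbb Q(y_n\mid n\in\mathbb Z)$ with the shift, and the tower of modular function fields $\mathbb Q(j(2^n\tau)\mid n\ge0)$ with $\tau\mapsto2\tau$.

The *Elementary Equivalence versus Isomorphism Problem* asks whether the first-order theory of a finitely generated field determines that field among all finitely generated fields. Its strong form asks for a single sentence. Rumely [Ru], building on J. Robinson [Ro], settled the case of global fields. After work of Pop [P1], [P2], [P3], Poonen [Po], Scanlon [Sc] and Dittmann [Di], the strong form was proved by Dittmann–Pop [D-P], assuming resolution of singularities in characteristic two. Finitely generated commutative rings are treated in [AKNS], and finitely generated algebras over many base rings in [DFI].

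We solve the corresponding problem for operator fields of characteristic zero. We know of no earlier treatment of it, apart from what [D-P] implies when the underlying field is finitely generated.

**Main Theorem.** *Every finitely generated operator field $K$ of characteristic zero is bi-interpretable with $\mathbb Z$. There is a sentence $\vartheta_K$ such that a finitely generated operator field $L$ of the same kind, of any characteristic, satisfies $\vartheta_K$ if and only if $L\cong K$.*

In particular, elementarily equivalent finitely generated operator fields of characteristic zero are isomorphic. The Main Theorem is deduced in Section 5 from the following two results, in which $K$ is as above.

**Theorem 1.1.** *If $K$ has infinite transcendence degree, then some definable family of subsets of $K^2$ has all finite subsets among its members.*

**Theorem 1.2.** *If $K$ has finite transcendence degree, then for some $m$ there is a definable relation $R\subset K\times\mathbb Z^m$ whose fibers $R_x$, $x\in K$, are pairwise distinct.*

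We add three remarks on the proofs and their scope.

First, the proof in [D-P] rests on defining prime divisors. No nontrivial valuation ring of $\mathbb Q(y_1,y_2,\dots)$ is definable in the language of rings, because this field has too many automorphisms. For Theorem 1.1 we instead define the groups of $n$-th powers, up to constants, uniformly in $n$. We store different elements modulo $p$-th powers for different primes $p$, and recover them by the Mason–Stothers inequality.

Second, in an infinite algebraic tower one must tell apart elements which are conjugate over any given set of parameters. For Theorem 1.2 we view the elements of $K$ as functions on a $p$-adic disc stable under a power of $\sigma$. Pfister forms express inequalities on a much larger space of valuations, and a recurrence argument singles out the disc. The use of Pfister forms together with the local-global principles of Jannsen and Kerz–Saito and Gabber's alterations is taken from [P3], [Di], [D-P]. Obtaining a bi-interpretation by comparing values is an idea of [Sc].

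Third, our formulas depend on $K$. We do not treat positive characteristic, or several commuting endomorphisms.

## 2. Local-global principles and smooth towers

### A) Notations and general facts

Throughout, $K$ is a finitely generated operator field of characteristic zero, $a$ is a generating tuple, and $k$ is the algebraic closure of $\mathbb Q$ in $K$.

**Notations/Remarks 2.1.**

1) In characteristic zero, a differential subfield of a finitely generated differential field is finitely generated [Ko, Ch. II, §11]. The same holds for fields with an endomorphism [Le, Theorem 4.4.1]. Hence $k$ is a number field, and the field of constants, respectively the fixed field of $\sigma$, is a finitely generated field. (If $\sigma$ is an automorphism, both fields lie in $\mathbb Q(\sigma^na\mid n\ge0)$, since their elements have finite orbits.)

2) The ring $\mathbb Z$ is definable in every finitely generated field of characteristic zero [Po], [Ro]. By 1), $\mathbb Z$ and therefore $k$ are definable in $K$.

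3) The ideal of polynomial relations over $\mathbb Q$ among the derivatives, respectively the transforms $\sigma^na$ with $n\ge0$, of $a$ is recursively enumerable. Indeed, by the Ritt–Raudenbush basis theorems [Ko, Ch. III], [Co, Ch. 3], it is finitely generated as a radical differential ideal, respectively as a perfect difference ideal. Relations involving negative powers of $\sigma$ reduce to these by shifting.

4) For a field $E$ of characteristic $\ne2$ put $H^n(E)=H^n(E,\mathbb Z/2)$. By the Milnor conjecture, the Pfister form $\langle\!\langle f_1,\dots,f_n\rangle\!\rangle=\bigotimes_i\langle1,-f_i\rangle$ is isotropic if and only if $(f_1)\cup\dots\cup(f_n)=0$ in $H^n(E)$; see [EKM, §§16, 23].

### B) Smooth towers

Let $k'|k$ be finite. Then $K'=K\otimes_kk'$ is a field. The derivations extend to $K'$, and so does any power of $\sigma$ which is trivial on $k$, by acting trivially on $k'$. We call the resulting finitely generated operator field a *modification* of $K$.

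A basis of $k'|k$ interprets $K'$ in $K$. So the trace on $K^n$ of a definable subset, or of a definable family of subsets, of $K'^n$ is definable in $K$. **It therefore suffices to prove Theorems 1.1 and 1.2 for a modification.**

For a finite place $v$ of $k$, let $\mathcal O\subset k$ be its valuation ring, $\widehat{\mathcal O}\subset k_v$ the completion, $\pi\in\mathcal O$ a uniformizer, and $\mathbb F_q$ the residue field. Consider the following hypothesis.

> **(H)** One has $\sqrt{-1}\in k$, and $q$ is odd. The field $K$ is the union of the function fields of a tower $X_0\leftarrow X_1\leftarrow\cdots$ of integral smooth affine $\mathcal O$-schemes with smooth transition maps. There are compatible points $P_n\in X_n(\mathbb F_q)$.

**Proposition 2.2.** *A differential field $K$ as above is a purely transcendental extension of a finitely generated field. Some modification of $K$ satisfies* (H).

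*Proof.* List the formal derivatives of the entries of $a$ in an orderly ranking. Call one *principal* if its value is algebraic over the field generated by its predecessors. If $y$ is principal and $\partial$ is one of the derivations, differentiating the minimal equation of $y$ shows that $\partial y$ lies in the field generated by the predecessors of $\partial y$. By Dickson's lemma, all but finitely many principal derivatives have the form $\partial y$ with $y$ principal.

Thus, from some point on, each derivative either lies in the field generated by its predecessors or is transcendental over it. So $K$ is purely transcendental over a finitely generated field $F\supset k$.

Choose a smooth affine model of $F$ over a ring of $S$-integers of $k$, and a closed point of odd residue characteristic. After enlarging $k$ we obtain a model $X$ over $\mathcal O$ with an $\mathbb F_q$-point, and $\sqrt{-1}\in k$. Take for the $X_n$ products of $X$ with affine spaces. ∎

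For difference fields, an *interval* is a finite interval $I$ of integers, contained in $\mathbb N$ if $\sigma^{-1}$ is not part of the structure.

**Proposition 2.3.** *Let $K$ be a difference field as above. After a modification and a change of generators, $\sigma$ is trivial on $k$, and there are affine open subschemes*
$$X\subset\operatorname{Spec}\mathcal O[a],\qquad Y\subset\operatorname{Spec}\mathcal O[a,\sigma a]$$
*and a point $P\in X(\mathbb F_q)$ with the following properties.*

1) *$X$ is smooth over $\mathcal O$, both projections are smooth morphisms $Y\to X$, and $(P,P)\in Y(\mathbb F_q)$.*

2) *For each interval $I$, the scheme $Y_I=Y\times_X\dots\times_XY$ of chains $(x_l)_{l\in I}$ in $X$ with $(x_l,x_{l+1})\in Y$ is integral, with generic point $(\sigma^la)_{l\in I}$.*

3) *Hypothesis* (H) *holds with $X_n=Y_{[0,n]}$, respectively $X_n=Y_{[-n,n]}$, and the points $P_I=(P,\dots,P)$.*

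*Proof.* Replace $\sigma$ by a power which is trivial on $k$, and put $F_n=k(a,\dots,\sigma^na)$.

*Step 1: a standard normalization.* Since $\sigma F_n\subset F_{n+1}$, the transcendence degrees of $F_{n+1}|F_n$ do not increase. If $b$ is a subtuple of $a$ and $\sigma^{n+1}b$ is algebraically independent over $F_n$, then $\sigma^nb$ is algebraically independent over $F_{n-1}$. So one subtuple $b$ gives a transcendence basis $\sigma^{n+1}b$ of $F_{n+1}|F_n$ for all large $n$. The degrees $[F_{n+1}:F_n(\sigma^{n+1}b)]$ do not increase either, so they are finite and constant for $n\ge M$, say.

Replace $a$ by $(a,\dots,\sigma^Ma)$. Now $\sigma^nF_1|\sigma^nF_0$ and $F_{n+1}|F_n$ have a common transcendence basis, over which they have the same degree. Hence $F_n$ and $\sigma^nF_1$ are linearly disjoint over $\sigma^nF_0$ for every $n$.

*Step 2: the models.* Choose smooth affine open parts $X,Y$ of the loci of $a$ and $(a,\sigma a)$ over $k$, such that both projections are smooth morphisms $Y\to X$. These varieties are geometrically integral. Spread them out and localize at an odd place where all these properties persist on the special fibers.

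The map $Y_{[0,n+1]}\to Y_{[0,n]}$ is smooth, and its generic fiber is integral by Step 1. This proves 2) by induction. Since $k$ is algebraically closed in $K$, assertion 2) survives finite extensions of $k$.

*Step 3: the point.* We use Hrushovski's theorem [Hr], in the form [Va, Theorem 0.1]. It says that an irreducible correspondence with dominant projections, on a geometrically irreducible variety over a finite field, meets the graph of every sufficiently large power of Frobenius.

So the special fiber of $Y$ has a geometric point $(x,\Phi x)$, with $\Phi$ such a power. The sequence $x_l=\Phi^lx$ satisfies $(x_l,x_{l+1})\in Y$ and has some period $N$. Enlarge $k$ so that it contains $\sqrt{-1}$ and the $x_l$ are rational over the residue field. Finally replace
$$\sigma,\ a,\ X,\ Y\qquad\text{by}\qquad\sigma^N,\ (a,\dots,\sigma^{N-1}a),\ Y_{[0,N-1]},\ Y_{[0,2N-1]},$$
and put $P=(x_0,\dots,x_{N-1})$. ∎

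For rational self-maps, Amerik [Am] used Hrushovski's theorem in the same way to find an invariant $p$-adic neighborhood.

**Corollary 2.4.** *Let $K$ be modified as above, and of infinite transcendence degree. Then every finite subset of $K$ lies in a subfield $L$ such that $K|L$ is a function field in one variable with field of constants $L$.*

*Proof.* It is enough to find $L$ with $K|L$ finitely generated and transcendental. We can then adjoin all but one element of a transcendence basis and take the relative algebraic closure. For differential fields such an $L$ exists by Proposition 2.2.

For difference fields let $r=\operatorname{td}(k(a)|k)$, and let $e\ge1$ be the relative dimension of $Y\to X$. Choose $N\ge0$ such that the given set lies in $k(\sigma^la\mid l\le N)$, and $M$ with $(M-N)e>r$. Put $L=k(\sigma^la\mid l\le N\text{ or }l\ge M)$. Then $K|L$ is finitely generated.

For $n\le N$ and $n'\ge M$, the function field of $Y_{[n,n']}$ has transcendence degree $r+(n'-n)e$. Omitting the generators with $N<l<M$ leaves a field of transcendence degree at most $2r+(N-n)e+(n'-M)e$, which is smaller. As $n,n'$ are arbitrary, $K|L$ is not algebraic. ∎

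### C) A local-global principle

**Notations/Remarks 2.5.** Assume (H).

1) Fix $u\in\mathcal O^\times$ which is not a square modulo $\pi$. Then $\langle\!\langle u,\pi\rangle\!\rangle$ is anisotropic over $k_v$.

2) Fix $c\in k^\times$ which is a square in $k_v$, and a nonsquare at the finitely many other places where $\langle\!\langle u,\pi\rangle\!\rangle$ is anisotropic.

3) A *$u$-valuation* of a field $E\supset k$ is a valuation, of any rank, which extends $v$ and in whose residue field $u$ is not a square.

We need three results. Let $R$ be the henselization of the valuation ring of a number field at a non-dyadic finite place.

- **Jannsen** [Ja, Theorem 0.4]. If $E$ is finitely generated of transcendence degree $r$ over a number field $l$ which is algebraically closed in $E$, then $H^{r+2}(E)\to\prod_\lambda H^{r+2}(El_\lambda)$ is injective. Here $\lambda$ runs over the places of $l$.
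- **Gabber** [ILO, Exposé X, Theorem 2.4]. Every finitely generated extension of $\operatorname{Quot}(R)$ has an extension of odd degree which is the function field of a regular projective flat $R$-scheme.
- **Kerz–Saito** [K-S, Theorem 8.1]. If $\mathcal X$ is such a scheme, integral of dimension $r+1$, then the residue map $H^{r+2}(\kappa(\mathcal X))\to\bigoplus_xH^{r+1}(\kappa(x))$ is injective. Here $x$ runs over the points of codimension one.

**Proposition 2.6.** *Let $E|k$ be finitely generated of transcendence degree $r$, with $\sqrt c\in E$. If some form $\langle\!\langle u,\pi,f_1,\dots,f_r\rangle\!\rangle$ is anisotropic over $E$, then $E$ has a $u$-valuation.*

*Proof.* Let $l$ be the algebraic closure of $k$ in $E$. By Jannsen's theorem the form is anisotropic over some $El_\lambda$. Then $\langle\!\langle u,\pi\rangle\!\rangle$ is anisotropic over $l_\lambda$, so $\lambda$ lies over $v$ by the choice of $c$. Let $R$ be the henselization at $\lambda$. It suffices to prove the following.

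*Claim. If $E'|\operatorname{Quot}(R)$ is finitely generated of transcendence degree $r$, and $(u)\cup\eta\ne0$ for some $\eta\in H^{r+1}(E')$, then $E'$ has a $u$-valuation.*

If $r=0$, then $E'$ is henselian with odd residue characteristic, and $u$ is not a square in $E'$. The claim follows.

Let $r>0$. An extension of odd degree preserves the nonvanishing, and $u$-valuations restrict to $u$-valuations. So by Gabber's theorem we may assume that $E'$ has a regular projective flat model over $R$. By Kerz–Saito there is a point $x$ of codimension one with $(u)\cup\partial_x\eta\ne0$ over $\kappa(x)$. If $x$ lies in the special fiber, its valuation is a $u$-valuation. Otherwise $\kappa(x)$ has a $u$-valuation by induction, and we compose it with the valuation of $x$. ∎

## 3. Two first-order tests

From now on $K$ is modified as in Section 2, so that (H) holds.

### A) Algebraic dependence

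**Lemma 3.1.** *Let $\alpha\in X_n(\widehat{\mathcal O})$ reduce to $P_n$. Let $f_1,\dots,f_j$ and $g_1,\dots,g_l$ be rational functions on $X_n$ which are regular at the $k_v$-point $\alpha$. Suppose that the $f_i$ vanish at $\alpha$ with linearly independent differentials, and that the $g_i(\alpha)$ are nonzero squares in $k_v$. Then $\langle\!\langle u,\pi,f_1,\dots,f_j\rangle\!\rangle$ is anisotropic over $K(\sqrt{g_1},\dots,\sqrt{g_l})$.*

*Proof.* Let $n'\ge n$. By Hensel's lemma, $\alpha$ lifts to a point of $X_{n'}(\widehat{\mathcal O})$ reducing to $P_{n'}$. By smoothness the $f_i$ extend to local coordinates $f_1,\dots,f_d$ on $X_{n'}\otimes k_v$ at this point. Taylor expansion embeds the function field of $X_{n'}$ in $k_v((f_1))\cdots((f_d))$. There the $g_i$ are squares, and the form is anisotropic by Springer's theorem. Since $n'$ is arbitrary, the lemma follows. ∎

The next test is the one of [P1], [Po], adapted to (H).

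**Proposition 3.2.** *Elements $x,y\in K$ are algebraically independent over $k$ if and only if there are $b,b'\in k$ such that $(x-b)(y-b')\neq0$ and $\langle\!\langle u,\pi,x-b,y-b'\rangle\!\rangle$ is anisotropic over $K$. In particular, algebraic dependence of pairs is definable.*

*Proof.* If $x,y$ are dependent, then $k(x,y)$ has cohomological dimension at most $3$, because $k$ is totally imaginary. So all these forms are isotropic.

Suppose that $x,y$ are independent rational functions on $X_n$. The points of $X_n(\widehat{\mathcal O})$ reducing to $P_n$ are Zariski dense. Hence $(x,y)$ is regular and submersive on a nonempty $v$-adically open set of such points. The image of this set is open in $k_v^2$, so it contains some $(b,b')\in k^2$. Apply Lemma 3.1. ∎

### B) Inequalities on an invariant disc

**Notations/Remarks 3.3.** Let $K$ be a difference field of finite transcendence degree $r\ge1$. Both projections $Y\to X$ are then étale.

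1) Let $D\subset X(\widehat{\mathcal O})$ be the set of points reducing to $P$. Choose $t=(t_1,\dots,t_r)$ in $\mathcal O[a]$, vanishing at $P$, such that $t\colon X\to\mathbb A^r_{\mathcal O}$ is étale at $P$. Then $t$ identifies $D$ with $(\pi\widehat{\mathcal O})^r$.

2) For $\alpha\in D$ there is a unique $\varphi(\alpha)\in D$ with $(\alpha,\varphi(\alpha))\in Y(\widehat{\mathcal O})$. Since both projections are étale, $\varphi$ is a bijection, and it permutes the finitely many congruence classes modulo each $\pi^m$.

3) For an interval $I\ni0$ put $\alpha_I=(\varphi^l\alpha)_{l\in I}\in Y_I(\widehat{\mathcal O})$. If $x\in K$ is a rational function on $Y_I$ which is regular at the $k_v$-point $\alpha_I$, we write $x(\alpha)$ for its value.

4) Let $D^\circ\subset D$ be the dense set of those $\alpha$ for which $t_1(\alpha),\dots,t_r(\alpha)$ are algebraically independent over $k$. For such $\alpha$, the map $x\mapsto x(\alpha)$ is a $k$-embedding $K\to k_v$. Moreover $\varphi(\alpha)\in D^\circ$ and $(\sigma x)(\alpha)=x(\varphi\alpha)$.

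5) Put $\gamma(x)=x^{2(q-1)}-ux^{q-1}+u$. If $\xi\in k_v$ and $v(\xi)\le0$, then $\gamma(\xi)$ is a nonzero square. Indeed, $\gamma(\xi)/\xi^{2(q-1)}\equiv1\pmod\pi$.

For $x_1,\dots,x_j\in K$, let $\mathrm T(x_1,\dots,x_j)$ be the statement:

> For all $f_1,\dots,f_r\in K^\times$, the form $\langle\!\langle u,\pi,f_1,\dots,f_r\rangle\!\rangle$ is isotropic over $K\big(\sqrt c,\sqrt{\gamma(x_1)},\dots,\sqrt{\gamma(x_j)}\big)$.

For fixed $j$ this is a first-order formula, since these extensions of bounded degree are uniformly interpretable in $K$.

**Key Lemma 3.4.** *Let $x_1,\dots,x_j\in K$.*

1) *If $\mathrm T(x_1,\dots,x_j)$ holds, then for every $\alpha\in D^\circ$ there is an $i$ with $v(x_i(\alpha))>0$.*

2) *Let $E\subset K$ be a finitely generated field containing $k$ and the $x_i$. Suppose that for every $u$-valuation $w$ of $E$ there is an $i$ with $w(x_i)>0$. Then $\mathrm T(x_1,\dots,x_j)$ holds.*

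*Proof.* To 1): Suppose that $v(x_i(\alpha))\le0$ for all $i$. Then the $\gamma(x_i)$ take nonzero square values at $\alpha$, hence at all nearby points. Choose a nearby $\alpha'\in D$ with $t(\alpha')=b\in k^r$. Lemma 3.1, applied to $f_i=t_i-b_i$ and to the functions $c,\gamma(x_1),\dots,\gamma(x_j)$, shows that $\mathrm T$ fails.

To 2): Suppose that $\mathrm T$ fails for $f_1,\dots,f_r$. Adjoin to $E$ the tuple $a$, the $f_i$, and the square roots of $c$ and of the $\gamma(x_i)$. The resulting field has transcendence degree $r$, and it has a $u$-valuation $w$ by Proposition 2.6. By hypothesis $w(x_i)>0$ for some $i$. Then the square $\gamma(x_i)$ has residue $u$, a contradiction. ∎

## 4. Definability of finite sets and of $p$-adic values

### A) Finite sets

Here $K$ has infinite transcendence degree. For $n\ge0$ put $G_n=k^\times\cdot(K^\times)^n$, where $(K^\times)^n$ is the group of $n$-th powers. The fact that algebraic dependence detects power functions is known from [A-R], [E-H].

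**Lemma 4.1.** *The groups $G_n$, $n\ge0$, form a definable family.*

*Proof.* For $x,x',z,z'\in K^\times$, let $\mathrm{Pow}(x,x';z,z')$ say that $x,z$ are algebraically independent, while each of the pairs $(x,x')$, $(z,z')$, $(xz,x'z')$ is dependent. This is definable by Proposition 3.2.

For independent $x,z$, we claim that $\mathrm{Pow}$ holds if and only if there is $\lambda\in\mathbb Q$ with
$$\operatorname{dlog}x'=\lambda\operatorname{dlog}x,\qquad\operatorname{dlog}z'=\lambda\operatorname{dlog}z\qquad\text{in }\Omega_{K|k}.$$
These equations imply the three dependences. Conversely, the first two dependences give $\operatorname{dlog}x'=\lambda\operatorname{dlog}x$ and $\operatorname{dlog}z'=\mu\operatorname{dlog}z$, with $\lambda$ algebraic over $k(x)$ and $\mu$ algebraic over $k(z)$. The third gives $\lambda=\mu$, so $\lambda\in k$. Taking residues at a zero of $x$ in $k(x,x')$ shows that $\lambda\in\mathbb Q$.

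Now put
$$G(z,z')=\{x_1'/x_2'\mid\exists\,x_1,x_2:\ \mathrm{Pow}(x_1,x_1';z,z')\wedge\mathrm{Pow}(x_2,x_2';z,z')\}.$$
This set is empty unless $z\notin k$ and $\operatorname{dlog}z'=(n/l)\operatorname{dlog}z$ with coprime integers $n$ and $l>0$. In that case we show that $G(z,z')=G_{|n|}$.

Suppose that $\mathrm{Pow}(x,x';z,z')$ holds. Choose integers $i,j$ with $in+jl=1$, and put $y=x'^{\,i}x^j$. Then $\operatorname{dlog}x'=n\operatorname{dlog}y$, so $x'\in k^\times y^n$. Conversely, given $b\in k^\times$ and $y\in K^\times$, choose $s$ transcendental over $k(y,z)$. The pairs $((ys)^l,b(ys)^n)$ and $(s^l,s^n)$ show that $by^n\in G(z,z')$.

So the nonempty sets $G(z,z')$ are exactly the $G_n$, each of which occurs for $z'=z^n$. ∎

**Lemma 4.2.** *Let $K|L$ be a function field in one variable of genus $g$ with field of constants $L$. Let $z\in K\setminus L$ have degree $\delta$, and let $p>4g+8\delta$. Suppose that $s\in L$ and $x\in K$ satisfy*
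$$\frac{x+z}{s+z},\ \frac{x+z+1}{s+z+1}\ \in\ L^\times\cdot(K^\times)^p.$$
*Then $x=s$.*

*Proof.* Put $\xi=x+z$ and $\zeta=s+z$. Write $\xi=b_1y_1^p\zeta$ and $\xi+1=b_2y_2^p(\zeta+1)$ with $b_i\in L^\times$. Then $p\deg y_i\le\deg\xi+\delta$.

A geometric point where $\xi\in\{0,-1,\infty\}$ is a point where $\zeta\in\{0,-1,\infty\}$, a zero or pole of $y_1$, or a zero of $y_2$. If $\xi$ is nonconstant, the Riemann–Hurwitz formula gives the Mason–Stothers inequality [Ma]
$$\deg\xi\ \le\ 2g-2+\#\,\xi^{-1}\{0,-1,\infty\}\ \le\ 2g-2+3\delta+\frac3p(\deg\xi+\delta).$$
As $p>6$, we get $\deg\xi\le4g+7\delta$. This bound also holds for constant $\xi$.

Hence $p\deg y_i\le4g+8\delta<p$, so $y_1,y_2\in L$. Thus $\xi=\beta_1\zeta$ and $\xi+1=\beta_2(\zeta+1)$ with $\beta_i\in L$. Since $\zeta\notin L$, this forces $\beta_1=\beta_2=1$. ∎

*Proof of Theorem 1.1.* The parameters of the family are $z,z_0\in K^\times$ and four elements $c_{j\varepsilon}\in K^\times$, with $j\in\{1,2\}$ and $\varepsilon\in\{0,1\}$. The corresponding member consists of all $(x_1,x_2)$ for which there is $n\ge0$ with
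$$z_0\in G_n,\qquad z\notin G_n,\qquad(x_j+z+\varepsilon)/c_{j\varepsilon}\in G_n\quad\text{for all }j,\varepsilon.\tag{$*$}$$
This family is definable by Lemma 4.1.

Let $S=\{(s_{i1},s_{i2})\mid1\le i\le N\}$ be a finite set. Choose $L$ as in Corollary 2.4, containing all $s_{ij}$, and let $z$ be a uniformizer at some place of $K|L$. Choose distinct primes $p_1,\dots,p_N$ exceeding the bound of Lemma 4.2. Choose integers $e_i$ with $e_i\equiv1\pmod{p_i}$ and $e_i\equiv0\pmod{p_l}$ for $l\ne i$. Put
$$z_0=z^{p_1\cdots p_N},\qquad c_{j\varepsilon}=\prod_i(s_{ij}+z+\varepsilon)^{e_i}.$$
The $i$-th element of $S$ satisfies $(*)$ with $n=p_i$.

Conversely, let $(x_1,x_2)$ satisfy $(*)$. Taking the order of $z_0$ at the chosen place shows that $n$ divides $p_1\cdots p_N$. Also $n\ne1$, because $z\notin G_n$. So $G_n\subset G_{p_i}$ for some $i$, and
$$(x_j+z+\varepsilon)/(s_{ij}+z+\varepsilon)\in G_{p_i}\quad\text{for all }j,\varepsilon.$$
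Since $k\subset L$, Lemma 4.2 gives $x_j=s_{ij}$. Hence $(*)$ defines $S$. ∎

### B) Values on the invariant disc

We return to Notations/Remarks 3.3. Let $(\tilde P_j)_j$ be a lift to $\mathcal O$ of the coordinates of $P$, and put
$$\chi=\prod_j\Big(1-u\Big(\frac{a_j-\tilde P_j}{\pi}\Big)^2\Big)^{-1}.$$
Every $u$-valuation $w$ satisfies $w(1-uy^2)=\min\{0,2w(y)\}$. So on any field containing $k(\sigma^la)$ one has
$$w(\sigma^l\chi)\ge0,\quad\text{with equality iff }\ \sigma^la\equiv\tilde P\pmod{\pi\mathcal O_w}.\tag{$\dagger$}$$
In particular, $\chi(\alpha)$ is a unit for all $\alpha\in D^\circ$.

For $x\in K$, $b\in k^r$, $b'\in k$ and $\rho,\rho'\in k^\times$, let $\mathrm{Val}(x;b,\rho,b',\rho')$ be the formula saying that there is $h\in K^\times$ such that $g=\sigma(h)/h$ satisfies
$$\mathrm T(\chi,\pi g)\quad\text{and}\quad\mathrm T\Big(\chi,\ g,\ \frac{\rho}{t_1-b_1},\dots,\frac{\rho}{t_r-b_r},\ \frac{x-b'}{\rho'}\Big).$$
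The first condition makes $v(h)$ monotone along the orbits of $\varphi$, like a Lyapunov function.

**Key Lemma 4.3.** *Let $x\in K$ and $\alpha\in D^\circ$.*

1) *If $\mathrm{Val}(x;b,\rho,b',\rho')$ holds and $t(\alpha)\equiv b\pmod{\rho\widehat{\mathcal O}}$, then $v(x(\alpha)-b')>v(\rho')$.*

2) *If $v(x(\alpha)-b')>v(\rho')$, then there are $b,\rho$ with $t(\alpha)\equiv b\pmod{\rho\widehat{\mathcal O}}$ such that $\mathrm{Val}(x;b,\rho,b',\rho')$ holds.*

*Proof.* To 1): By Key Lemma 3.4, 1), the condition $\mathrm T(\chi,\pi g)$ gives $v(g)\ge0$ at every point of $D^\circ$. So the sequence $v(h(\varphi^n\alpha))$, $n\ge0$, is nondecreasing.

For large $m$, the function $v(h)$ is constant on the congruence class of $\alpha$ modulo $\pi^m$. Since $\varphi$ permutes the finitely many classes, some $\varphi^n\alpha$ with $n\ge1$ lies in the class of $\alpha$. The first $n+1$ terms of the sequence are therefore equal, and $v(g(\alpha))=0$.

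Now apply Key Lemma 3.4, 1) to the second condition. All its entries except the last have valuation $\le0$ at $\alpha$. So the last has positive valuation.

To 2): Choose an interval $I\ni0$ such that $x$ lies in the function field $E$ of $Y_I$. Write $(x-b')/\rho'=y/y'$ with $y,y'$ in the coordinate ring of $Y_I$. Then $v(y(\alpha))>v(y'(\alpha))$. Choose $m>v(y'(\alpha))$, put $\rho=\pi^m$, and choose $b\in\mathcal O^r$ with $b\equiv t(\alpha)\pmod{\pi^m}$. Put
$$g=\prod_{l\in I}\frac{\sigma^l\chi}{\chi}.$$
Each factor has the form $\sigma(h)/h$ by telescoping, and hence so does $g$.

We verify both conditions by Key Lemma 3.4, 2). Let $w$ be a $u$-valuation of $E$. If $w(\chi)>0$, there is nothing to check. Otherwise $w(\chi)=0$, and $(\dagger)$ gives
$$w(g)=\sum_{l\in I}w(\sigma^l\chi)\ge0.$$
So $w(\pi g)>0$, which settles the first condition.

For the second we may further assume that $w(g)=0$ and $t\equiv b\pmod{\pi^m\mathcal O_w}$, since otherwise one of its entries has positive value. By $(\dagger)$, the tuple $(\sigma^la)_{l\in I}$ is then an $\mathcal O_w$-point of $Y_I$ reducing to $P_I$.

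Reduce this point modulo $\pi^m$, and compare it with the image of $\alpha_I$ under $\widehat{\mathcal O}/\pi^m=\mathcal O/\pi^m\to\mathcal O_w/\pi^m$. These are two points of $Y_I$ over a local ring. Both reduce to $P_I$, and both have image $b$ under $t$, which is étale at $P_I$. So they coincide. It follows that
$$w(y')=v(y'(\alpha))\,w(\pi)\ <\ \min\{v(y(\alpha)),m\}\,w(\pi)\ \le\ w(y).$$
Thus the last entry $y/y'$ has positive value. ∎

*Proof of Theorem 1.2.* A differential field of finite transcendence degree is a finitely generated field by Proposition 2.2. We forget its derivations and regard it as a difference field with $\sigma=\mathrm{id}$. So let $K$ be a difference field. As $k$ is a definable image of a power of $\mathbb Z$, it suffices to find a definable relation in $K\times k^m$ with pairwise distinct fibers.

If $K=k$, take equality. Otherwise take $\mathrm{Val}$. Given $x\ne x'$, fix $\alpha\in D^\circ$. Then $x(\alpha)\ne x'(\alpha)$, so there are $b'\in k$ and $\rho'\in k^\times$ with
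$$v(x(\alpha)-b')>v(\rho')\ge v(x'(\alpha)-b').$$
Key Lemma 4.3, 2) gives $b,\rho$ with $t(\alpha)\equiv b\pmod{\rho\widehat{\mathcal O}}$ such that $\mathrm{Val}(x;b,\rho,b',\rho')$ holds. By Key Lemma 4.3, 1), $\mathrm{Val}(x';b,\rho,b',\rho')$ fails. ∎

## 5. Proof of the Main Theorem

Let $K$ be the given operator field, without modification. Add to the language the definable function $x\mapsto x^{-1}$, with $0^{-1}=0$. Then $K$ is a finitely generated structure in a finite language.

### A) The bi-interpretation

Enumerate effectively the terms in the generators $a$, so that subterms come first. Let $\nu\colon\mathbb N\to K$ send $n$ to the value of the $n$-th term. This map is onto. By Notations/Remarks 2.1, 3), equality and all operations of $K$ pull back to arithmetical relations. So $\nu$ interprets $K$ in $\mathbb Z$, and every definable relation on $K$ pulls back to an arithmetical one.

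In the other direction, $\mathbb Z$ is a definable subring of $K$. The relation $\nu(n)=n'$ between integers is arithmetical. To obtain a bi-interpretation, it remains to show that $\nu$ is definable in $K$.

*Case 1: infinite transcendence degree.* One has $\nu(n)=x$ if and only if some member $S$ of the family in Theorem 1.1 has the following property. The set $S\cap(\{0,\dots,n\}\times K)$ is the graph of a function on $\{0,\dots,n\}$ which obeys the recursion for evaluating terms and takes the value $x$ at $n$. This is a first-order condition.

*Case 2: finite transcendence degree.* Let $R$ be as in Theorem 1.2. The set
$$R^*=\{(n,\mathbf n)\in\mathbb N\times\mathbb Z^m\mid(\nu(n),\mathbf n)\in R\}$$
is arithmetical, hence definable in $K$. Since the fibers of $R$ are distinct,
$$\nu(n)=x\iff\forall\,\mathbf n\in\mathbb Z^m\ \big((n,\mathbf n)\in R^*\leftrightarrow(x,\mathbf n)\in R\big).$$

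In both cases $K$ is bi-interpretable with $\mathbb Z$.

### B) The sentence

By Khélif's theorem [AKNS, Proposition 2.28], a finitely generated structure in a finite language which is bi-interpretable with $\mathbb Z$ satisfies a sentence all of whose finitely generated models are isomorphic to it. Apply this to $K$ and eliminate the symbol for inversion. The resulting sentence is $\vartheta_K$. ∎
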